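\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ket}[1]{| #1 \rangle}
\def\co{{\cal O}}
\def\cn{{\cal N}}
\def\cu{{\cal U}}
\def\cb{{\cal B}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\EE{\mathbb{E}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\hgt{{\rm ht}}
\def\dist{{\rm dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\pf}{\noindent{\bf Proof}\,\, }
\newcommand{\qed}{\mbox{\rule[0pt]{1.5ex}{1.5ex}}}

\begin{document}
\begin{center}
{\LARGE\bf Solving Pell's equation and computing unit groups\\[1mm]
in logarithmic quantum depth}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Pell's equation $x^2-dy^2=1$ is solved, in the computational sense, by finding the logarithm $R$ of its least positive solution. Hallgren's quantum algorithm does this in polynomial time, and later work extended it to the units of number fields of any degree. These algorithms reduce ideals in superposition. That is a computation of Euclid's type, for which no polylogarithmic depth circuits are known. We show that it is unnecessary. For any $n$ at least the input length, $R$ can be found to $n$ binary places, with failure probability $2^{-n}$, by one execution of a quantum circuit of depth $O(\log n)$ together with classical polynomial time pre- and post-processing. The same holds for unit groups, $S$-unit groups and the principal ideal problem in number fields of arbitrary degree. With unbounded fan-out gates the depth is constant. No unproved hypothesis is used.

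The algorithm has two parts. First we write down an unreduced basis for a product of ideals and turn it into a quantum state that depends, up to a tiny error, only on the lattice spanned. Fourier sampling these states gives multiples of $1/R$ that are too large and too imprecise for continued fractions. Then we prove that one classical lattice reduction, applied to many such samples, recovers $R$.
\end{abstract}

\begin{center} {\large\bf CONTENTS}\\[3mm]
\begin{tabular}{rl}
{\bf 1} & The computational task of solving Pell's equation in low depth\\
 & \hspace{3mm}{\bf 1.1} Approach for the shallow quantum algorithm\\
 & \hspace{3mm}{\bf 1.2} Note to the reader\\
{\bf 2} & Ideal lattices and periodicity\\
{\bf 3} & Reduced presentations\\
{\bf 4} & Products of ideals without reduction\\
{\bf 5} & The periodic function: a state for each ideal lattice\\
{\bf 6} & Preparing the states in logarithmic depth\\
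{\bf 7} & Summary of the construction\\
{\bf 8} & The quantum algorithm for sampling the dual lattice\\
{\bf 9} & Recovering the periods from imprecise samples\\
{\bf 10} & Further remarks\\
 & References
\end{tabular}
\end{center}

\section{The computational task of solving Pell's equation in low depth}\label{task}

Let $d$ be a positive integer that is not a square. Let $(x_1,y_1)$ be the least positive solution of $x^2-dy^2=1$ and put $R=\ln(x_1+y_1\sqrt d)$. The solution may have exponentially many digits. One therefore asks for $R$, or for $x_1+y_1\sqrt d$ as a {\bf power product} $\prod\alpha_j^{n_j}$ of field elements, with the $\alpha_j$ and $n_j$ written in polynomially many bits. Hallgren's algorithm \cite{hal07}, as presented in Jozsa's notes \cite{joz03}, approximates $R$ in quantum polynomial time with inverse polynomial success probability. We ask how many layers of quantum gates are really needed.

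\begin{definition}\label{model}
A task with size parameter $n$ is solved in {\bf logarithmic quantum depth} if the following procedure is correct with probability at least $1-2^{-n}$.\\
(a) A randomised classical polynomial time computation writes down a circuit of depth $O(\log n)$, made of Hadamard, ${\rm diag}(1,i)$, NOT, CNOT and Toffoli gates.\\
(b) The circuit is run once on $\ket{0\ldots0}$ and measured.\\
(c) A classical polynomial time computation produces the answer.
\end{definition}

Gates may act on any qubits, with disjoint supports in each layer. This is the sense in which Cleve and Watrous \cite{cw} factor integers in logarithmic depth.

We treat Pell's equation as one case of a general task. We are given a number field $K=\QQ(\vartheta)$ of degree $m\ge2$, by the monic integer minimal polynomial of $\vartheta$. We are also given $\ZZ$-bases for an order $\co\subset K$ and for invertible ideals $\fa_1,\ldots,\fa_k\subseteq\co$, where $k\geq0$. Let $n$ be any integer at least the length of this input; we may assume that $n$ is large. The task is to find generators of the group
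\[ \cu=\{(z,\alpha)\in\ZZ^k\times K^\times:\ \alpha\co=\fa_1^{z_1}\cdots\fa_k^{z_k}\}, \]
with each $\alpha$ given as a power product. For $k=0$ this is the unit group of $\co$.

Our result (theorem \ref{main}) is that {\em this task, and the computation of $R$ to within $2^{-n}$, can be solved in logarithmic quantum depth}. The degree $m$ is not assumed to be bounded.

\subsection{Approach for the shallow quantum algorithm}

The ideals at distances $1,2,4,\ldots,2^N$ along Hallgren's principal cycle can be computed classically. The circuit only has to multiply those selected by its control qubits. The difficulty is to forget how the product was formed, so that equal lattices interfere. We proceed in three steps.

(a) We represent an ideal $I$ by the lattice $I\oplus I^{-1}$. After a classical precomputation, a basis of this lattice for any product of the chosen ideals is given by a formula in iterated products. The basis vectors are exponentially long.

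(b) We do not shorten them. We form the superposition of all lattice points in a box that is much larger still. This state does not remember the basis, and it can be prepared from the long basis by parallel arithmetic.

(c) A large box makes the state very sensitive to small movements of the lattice. Fourier sampling then returns numbers $j/R$, accurate to $2^{-N}$, in which $j$ has many more than $N$ digits. Raising $N$ enlarges the box, so the accuracy never catches up with the size of $j$. However the number of digits of $j$ grows only {\em linearly} with $N$. We show that this is slow enough for simultaneous Diophantine approximation to succeed.

\subsection{Note to the reader}

Hallgren's algorithm was improved in space and success probability by Schmidt \cite{sch}. It was extended to fields of fixed degree in \cite{hal05,sv}, to arbitrary degree by Eisentr\"ager, Hallgren, Kitaev and Song \cite{ehks}, and to $S$-units by Biasse and Song \cite{bs}. The period finding problem behind these results is analysed in \cite{bdf}. De Boer and Felderhoff \cite{bf} precompute powers of ideals in order to lessen the use of LLL reduction in the circuit, but some remains. All of these algorithms for ideals use continued fractions or LLL in superposition. We know of no earlier polylogarithmic depth bound for any of these problems, even for Pell's equation.

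Several ideas below are borrowed. Precomputing repeated squares to lower the depth comes from \cite{cw}, and constant depth with fan-out from H\o yer and \v Spalek \cite{hs}. Encoding an ideal by a superposition of its points, and the general shape of sections \ref{lattices} and \ref{reduced}, come from \cite{ehks,bs} (see also \cite{schoof}). Regev \cite{reg09} prepares very wide lattice states from a poor basis. The isomorphism $\fb\oplus\fb^{-1}\cong\co^2$ is classical, and our use of it is related to the normal presentations of ideals in \cite{pz}. Rounded shears are familiar from integer wavelet transforms \cite{cdsy}. The measurement is Kitaev's phase estimation \cite{kit}. Trading accuracy for more samples goes back to Seifert \cite{sei} and is central in \cite{reg25}, and our last step is a form of the lattice attack on approximate common divisors \cite{dghv}. What is new is the removal of all reduction from the circuit, and the proof that the resulting samples still determine the periods.

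We use the following known facts.
\begin{itemize}
\item[(F1)] Hermite normal forms and integer solutions of linear systems can be found in polynomial time \cite{kb}. Hence so can products and inverses of invertible ideals.
\item[(F2)] Given a positive definite rational quadratic form $q$ on $\ZZ^t$, the LLL algorithm \cite{lll} finds in polynomial time a basis $a_1,\ldots,a_t$ with this property: if $a'_1,\ldots,a'_r\in\ZZ^t$ are independent then $q(a_j)\le2^{t-1}\max_iq(a'_i)$ for $j\le r$. Also $q(a_1)^{1/2}\leq 2^{t/4}({\rm covolume})^{1/t}$.
\item[(F3)] Iterated addition, iterated multiplication and division with remainder of integers have uniform threshold circuits of polynomial size and constant depth \cite{hab}.
\item[(F4)] A threshold gate has an exact quantum circuit of polynomial size and constant depth, made of one-qubit gates and unbounded fan-out gates \cite{tt}.
\end{itemize}

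\section{Ideal lattices and periodicity}\label{lattices}

Let $V=K\otimes\RR$. We identify $V$ with $\RR^m$ using the given basis $\omega_1,\ldots,\omega_m$ of $\co$, so that $\co=\ZZ^m$. Throughout, $\|\cdot\|$ is the maximum norm on coordinates, or the associated operator norm, and distances refer to this norm. With $\sigma$ running over the embeddings of $K$ in $\CC$, write
\[ |v|=\max_\sigma|\sigma(v)|,\qquad \cn(v)=\prod_\sigma|\sigma(v)|,\qquad \hgt(v)=\max(|v|,|v^{-1}|). \]
Both $|\cdot|$ and $\hgt$ are submultiplicative.

\begin{definition}
An {\bf ideal lattice} is a set $I=u\fa\subset V$, where $u\in V^\times$, $\fa$ is an invertible fractional ideal and $\cn(u)\cn(\fa)=1$. The pair $(u,\fa)$ is a {\bf presentation} of $I$.
\end{definition}

Ideal lattices have covolume 1 and form an abelian group under multiplication, with identity $\co$. A nonzero $v\in I$ is invertible in $V$ and has $\cn(v)=[I:v\co]\ge1$.

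Write $V$ as a product of copies of $\RR$ and $\CC$, one for each infinite place. We choose a basis $\nu_1,\ldots,\nu_{m-1}$ for the elements of trace zero. It contains, for each complex place, the vector equal to $\sqrt{-1}$ there and 0 elsewhere. It also contains, for each place $j\ne1$, the vector equal to $1/d_1$ at place 1, to $-1/d_j$ at place $j$ and to 0 elsewhere, where $d_j\in\{1,2\}$ is the local degree. For $x\in\RR^{m-1}$ put $\hat x=\sum x_i\nu_i$. Then $|\nu_i|\le1$ and $\|x\|\le2|\hat x|$.

Let $P_1,\ldots,P_{k'}$ be the following ideal lattices. First come $P_i=\cn(\fa_i)^{-1/m}\fa_i$ for $i\le k$. Then, for each real place, comes the {\bf sign lattice} $\epsilon\co$, where $\epsilon\in V$ is $-1$ at that place and $1$ elsewhere. Put $r=k'+m-1$ and $G=\ZZ^{k'}\times\RR^{m-1}\subseteq\RR^r$. Define a homomorphism $\Phi$ on $G$, and its group of periods, by
\begin{equation}\label{phi}
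\Phi(z,x)=\exp(\hat x)\prod_iP_i^{z_i},\qquad \Lambda=\ker\Phi .
\end{equation}
Multiplying out gives a presentation $(u(g),\fa(g))$ of $\Phi(g)$ for $g=(z,x)$, with $\fa(g)=\prod_{i\le k}\fa_i^{z_i}$.

\begin{proposition}\label{onto}
The map $\lambda=(z,x)\mapsto((z_1,\ldots,z_k),1/u(\lambda))$ is a homomorphism from $\Lambda$ onto $\cu$.
\end{proposition}

\pf If $\lambda\in\Lambda$ then $\fa(\lambda)=u(\lambda)^{-1}\co$, so $u(\lambda)\in K$ and the image is in $\cu$. Conversely let $(z,\alpha)\in\cu$. The element $\cn(\alpha)^{1/m}/\alpha$ has norm 1. After its signs at the real places are corrected, it is the exponential of an element of trace zero. This gives a preimage. \qed

\medskip\noindent{\bf Example}\,\, Take $\co=\ZZ[\sqrt d]$ and $k=0$, and omit the sign lattices (everything below except proposition \ref{onto} allows this). Then $G=\RR$ and $\Phi(x)=\{(e^x\xi,e^{-x}\overline\xi):\xi\in\co\}$. This equals $\co$ exactly when $(e^x,e^{-x})$ is a unit, i.e.\ when $e^x$ is a power of $x_1+y_1\sqrt d$. Hence $\Lambda=R\ZZ$.

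\section{Reduced presentations}\label{reduced}

Reduction will be used only in the classical parts of the algorithm. We collect the bounds that it provides.

\begin{proposition}\label{bounds}
There is an absolute integer constant $C_0$ such that the following hold with $\kappa=n^{C_0}$.\\
(i) We have $n,m,r\le\kappa$ and $|\omega_i|\le2^\kappa$. For $v\in V$ we have $2^{-\kappa}|v|\le\|v\|\le2^\kappa|v|$, and multiplication by $v$ has norm at most $2^\kappa|v|$.\\
(ii) Every ideal lattice has a {\bf reduced} presentation $(v,\fb)$, meaning that $\fb\subseteq\co$, $\cn(\fb)\le2^\kappa$ and $\hgt(v)\le2^\kappa$. It also has a basis matrix $A$ with $\|A\|,\|A^{-1}\|\le2^\kappa$.\\
(iii) Given a rational $g\in G$ we can compute a power product $\alpha$ and a reduced presentation $(v,\fb)=(u(g)/\alpha,\ \alpha\fa(g))$ of $\Phi(g)$, with $\fb$ exact and $v$ correct to $p$ bits. The time is polynomial in $n$, $p$ and the length of $g$.\\
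(iv) $\Lambda$ is a lattice of rank $r$ and covolume at most $2^\kappa$. Its nonzero vectors have norm at least $1/(2m)$. It contains $r$ independent vectors whose norms sum to at most $2^\kappa$.
\end{proposition}

\pf Call a quantity {\em moderate} if it is at most $2^{n^{O(1)}}$. We show that all the bounds are moderate and choose $C_0$ afterwards.

(i) The entries of the matrix $(\sigma(\omega_i))$ are moderate, and the square of its determinant is a nonzero integer. So its inverse is moderate too.

(ii) Let $I=u\fa$. Choose $\tilde u\in K$ with $\tilde u/u$ and $u/\tilde u$ within $1/2$ of 1 in every embedding. The fractional ideal $(\tilde u\fa)^{-1}$ has covolume at most $2^m$. By (F2) it has a nonzero element $\alpha/\tilde u$ of norm at most $2^{m+1}$, where $\alpha\in\fa^{-1}$. Then $w=\alpha/u\in I^{-1}$ has moderate $|w|$. Since $\cn(w)\ge1$ we get $|w^{-1}|\le|w|^{m-1}$. Thus $(v,\fb)=(u/\alpha,\alpha\fa)$ has moderate $\hgt(v)$ and moderate $\cn(\fb)=\cn(w)$. For $A$ take the Hermite basis of $\fb$ multiplied by $v$.

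(iii) Start from the $P_i^{\pm1}$, the $\exp(\pm\nu_i)\co$ and the exponential of the fractional part of $g$. Apply square-and-multiply, reducing as in (ii) after every product, and record the elements $\alpha$. These and the ideals are exact and of polynomial size. Each step at most doubles the relative error of $v$ in each embedding, apart from second order and rounding terms. So polynomially many working digits suffice.

(iv) Suppose that $(z,x)\in\Lambda$ has norm below $1/(2m)$. Then $z=0$, $|\hat x|<1/2$ and $u=\exp(\hat x)\in\co$. As $|u-1|<1$, the integer $\cn(u-1)$ is zero. So $u=1$ and $x=0$.

Next, only moderately many ideals $\fb$ occur in (ii), as we see by counting Hermite forms. The elements $v$ that occur can be split into moderately many classes, with $|v/v'-1|\le1/(10r)$ inside each class. Let ${\bf u}_i$ be the $i$th unit vector of $\RR^r$. By the pigeonhole principle there are moderate integers $j>j'\geq 0$ for which $\Phi(j{\bf u}_i)$ and $\Phi(j'{\bf u}_i)$ have the same $\fb$ and the same class. Then $\Phi((j-j'){\bf u}_i)=(v/v')\co$. The logarithm of $v/v'$ has trace zero and coordinates at most $2/(5r)$. Hence $\Lambda$ has a vector within $2/(5r)$ of $(j-j'){\bf u}_i$. These $r$ vectors form a strictly diagonally dominant matrix, so they are independent. They also bound the covolume. \qed

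\begin{proposition}\label{exact}
Given a rational vector within $2^{-4\kappa}$ of $\lambda\in\Lambda$, we can compute $1/u(\lambda)$ as a power product in polynomial time.
\end{proposition}

\pf Round the first $k'$ coordinates to obtain $g=\lambda+(0,y)\in G$, and compute $v,\fb,\alpha$ for $g$. Since $v\fb=\exp(\hat y)\co$, the element $\xi=\exp(\hat y)/v$ lies in $\co$. We have $\|\xi-1/v\|\le 2^{2\kappa}\cdot2m2^{-4\kappa}<1/4$, so $\xi$ is found by rounding. Finally $1/u(\lambda)=\exp(\hat y)/u(g)=\xi/\alpha$. \qed

\medskip From now on $\kappa$ is fixed and large, and constants implied by $O(\cdot)$ are absolute. We set
\begin{equation}\label{params}
s=\kappa^2,\quad \ell=\kappa^8,\quad t=\kappa^{10},\quad N=\kappa^{11},\quad T=\kappa^{16},\quad W=2^{2T},\quad\delta=2^{-2T},\quad Q=W/\delta=2^{4T}.
\end{equation}
The circuit will use jumps of length up to $2^N$, and a box of half-width $W$ in which lattice points are resolved to $\delta$. The numbers $s$, $\ell$ and $t$ count repetitions.

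\section{Products of ideals without reduction}\label{products}

Let $\fb_0,\ldots,\fb_J\subseteq\co$ be invertible ideals and put $M=\prod_j\cn(\fb_j)$.

\begin{proposition}\label{pairs}
In classical polynomial time we can find $\beta_j\in\fb_j$ and $\gamma_j\in\fb_j^{-1}$ with $\beta_j\gamma_j\equiv1$ modulo $M\co$.
\end{proposition}

\pf Drop the index $j$ and let $\alpha_1,\ldots,\alpha_m$ be a basis of $\fb$. Since $\fb\fb^{-1}=\co$, by (F1) we can find $\alpha'_i\in\fb^{-1}$ such that the elements $u_i=\alpha_i\alpha'_i\in\co$ sum to 1.

Work in the finite ring $\co/M\co$, and let $l=1+\lceil m\log_2M\rceil$. The chain of ideals generated by the powers of $u_i$ is constant from $u_i^l$ onwards. So we can solve the linear equation $u_i^{2l}w_i=u_i^l$. Put $y_i=u_i^{l-1}w_i$ and $\iota_i=u_iy_i$. Then $\iota_i$ is idempotent and $(1-\iota_i)u_i^l=0$. Thus $\prod_i(1-\iota_i)$ annihilates $(\sum u_i)^{ml}=1$ and is zero. It follows that the elements $f_i=\iota_i\prod_{h<i}(1-\iota_h)$ are orthogonal idempotents with sum 1.

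Lift the $f_i$ and $y_i$ to $\co$, and put $\beta=\sum f_i\alpha_i$ and $\gamma=\sum f_iy_i\alpha'_i$. All products $\alpha_i\alpha'_h$ lie in $\co$. Hence modulo $M\co$ we have $\beta\gamma\equiv\sum f_iy_iu_i\equiv\sum f_i\iota_i\equiv1$. \qed

\medskip For an ideal lattice $I$ write $L(I)=I\oplus I^{-1}\subset V^2=\RR^{2m}$. Let $(v_j,\fb_j)$ be presentations of ideal lattices $I_j$. For $c\in\{0,1\}^J$, with the convention $c_0=1$, put $I_c=\prod I_j^{c_j}$.

\begin{proposition}\label{basis}
Let $v=\prod v_j^{c_j}$. Let $\beta$ and $\gamma$ be obtained from $\prod\beta_j^{c_j}$ and $\prod\gamma_j^{c_j}$ by reducing each coordinate modulo $M^2$ into $[0,M^2)$. Then $L(I_c)=B\,\ZZ^{2m}$, where
\begin{equation}\label{shears}
B=\begin{pmatrix}1&0\\ \theta_1&1\end{pmatrix}\begin{pmatrix}1&\theta_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ \theta_3&1\end{pmatrix},\qquad
\theta_1=\frac{\gamma v^{-2}-v^{-1}}{M},\quad\theta_2=Mv,\quad\theta_3=\frac{\beta-v^{-1}}{M}.
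\end{equation}
\end{proposition}

\pf Let $\fb=\prod\fb_j^{c_j}$. Then $M\in\fb$, so $M\fb^{-1}\subseteq\co\subseteq\fb^{-1}$. Before the coordinates are reduced we have $\beta\in\fb$, $\gamma\in\fb^{-1}$ and $\beta\gamma\equiv1$ modulo $M\co$. Changing $\beta$ or $\gamma$ by an element of $M^2\co$ preserves all three facts, because $M\gamma\in\co$. Put $\xi=(\beta\gamma-1)/M\in\co$. Then
\[ B_0=\begin{pmatrix}\beta&M\\ \xi&\gamma\end{pmatrix}\qquad\mbox{has}\qquad B_0^{-1}=\begin{pmatrix}\gamma&-M\\-\xi&\beta\end{pmatrix}. \]
The first matrix maps $\co^2$ into $\fb\oplus\fb^{-1}$ and the second maps $\fb\oplus\fb^{-1}$ into $\co^2$. Hence $L(I_c)={\rm diag}(v,v^{-1})B_0\,\co^2$. The matrices ${\rm diag}(v,v^{-1})B_0$ and $B$ both have determinant 1, top row $(v\beta,Mv)$ and bottom right entry $\gamma/v$. As $Mv$ is invertible, they are equal. \qed

\medskip\noindent{\bf Remark}\,\, The division by $M^2$ matters. With it, the entries of $B$ have a number of digits linear in the number of nontrivial factors. Without it the number would be quadratic, which is too many for section \ref{recover}.

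\section{The periodic function: a state for each ideal lattice}\label{states}

Let $\cb=[-W,W)^{2m}$. For an ideal lattice $I$ put
\[ Y(I)=\bigcup_{q\in L(I)\cap\cb}\big(q+[0,\delta)^{2m}\big), \]
and let $\psi_I\in L^2(\RR^{2m})$ be the indicator function of $Y(I)$, scaled to be a unit vector. Our periodic function is $x\mapsto\psi(x)=\psi_{\Phi(x)}$, where from now on $x$ denotes a point of $G$.

By proposition \ref{bounds}(ii), $L(I)$ has a basis matrix $A$ with $\|A\|,\|A^{-1}\|\le2^\kappa$. So its nonzero vectors have norm at least $2^{-\kappa}$, and the small cubes in $Y(I)$ are disjoint. The cell $q+A[0,1)^{2m}$ has volume 1 and lies within $2^\kappa$ of $q$. Therefore an axis-parallel cube of side $a\geq W$ contains between $(a-2^{\kappa+1})^{2m}$ and $(a+2^{\kappa+1})^{2m}$ lattice points. In particular this number lies between
\begin{equation}\label{count}
(1-2^{-T})a^{2m}\qquad\mbox{and}\qquad(1+2^{-T})a^{2m}.
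\end{equation}

\begin{proposition}\label{overlap}
Let $x,y\in G$.\\
(i) If $\|y\|\le2^{-6\kappa}/Q$ then $\langle\psi(x),\psi(x+y)\rangle\ge1-2^{-3\kappa}$.\\
(ii) If $\dist(y,\Lambda)>2^{7\kappa}/Q$ then $0\le\langle\psi(x),\psi(x+y)\rangle\le3/4$.
\end{proposition}

\pf Write $L=L(\Phi(x))$ and $L'=L(\Phi(x+y))$.

(i) The integer coordinates of $y$ vanish. So $L'=(1+E)L$, where $1+E={\rm diag}(\exp\hat y,\exp(-\hat y))$ and $\|E\|\le2m2^\kappa\|y\|$. A point $q\in L$ with $\|q\|\le W-1$ is moved by at most $\delta Q\|E\|$ and stays in $\cb$. The old and new small cubes share a fraction at least $1-2mQ\|E\|\ge1-2^{-4\kappa}$ of their volume. By (\ref{count}) the inner product is at least $(1-2^{-4\kappa})(1-3\cdot2^{-T})$.

(ii) Suppose that the inner product exceeds $3/4$. Let $Z$ be the set of points of $L\cap\cb$ within $\delta$ of $L'$. Only their cubes can meet $Y(\Phi(x+y))$, so (\ref{count}) gives $|Z|>0.7(2W)^{2m}$. Let $q\in L$ have $\|q\|\le W/(20m)$. The sets $Z$ and $Z+q$ lie in a cube of side $2W(1+1/(40m))$, which contains fewer than $1.1(2W)^{2m}$ points of $L$. So they intersect, and $q$ is within $2\delta$ of $L'$.

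Let $q_1,\ldots,q_{2m}$ be the columns of the basis matrix $A$ of $L$. We apply the last conclusion to the multiples $jq_i$ with $1\le j\le2^{-2\kappa}W$. By lemma \ref{multiples} below there are $q'_i\in L'$ with $\|q_i-q'_i\|\le2^{2\kappa+1}/Q$. Define a linear map $E$ by $(1+E)q_i=q'_i$. Then $\|E\|\le2^{4\kappa}/Q$ and $(1+E)L\subseteq L'$. The index is $|\det(1+E)|<2$, so $(1+E)L=L'$.

Let $\Theta$ be multiplication by some $\omega_i$, or the projection of $V^2$ onto its first summand. It has norm at most $2^{2\kappa}$ and maps each of $L$ and $L'$ into itself. Hence $\Theta E-E\Theta=\Theta(1+E)-(1+E)\Theta$ maps $L$ into $L'$. It sends each $q_i$ to a vector of norm at most $2^{7\kappa+1}/Q<2^{-\kappa}$, so it is zero. Thus $1+E$ preserves both summands and acts on the first as multiplication by some $u\in V$. By proposition \ref{bounds}(i), $|u-1|\le2^{6\kappa}/Q$.

Now $u\Phi(x)=\Phi(x+y)$, so $\Phi(y)=u\co$ and $\cn(u)=1$. Therefore $\log u$ has trace zero, and its coordinates are at most $2^{7\kappa}/Q$. Subtracting them from $y$ gives a point of $\Lambda$, contrary to hypothesis. \qed

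\begin{lemma}\label{multiples}
Suppose that the nonzero vectors of a lattice have norm greater than $3\varepsilon$. If $y,2y,\ldots,j_0y$ are all within $\varepsilon$ of the lattice then $y$ is within $\varepsilon/j_0$ of it.
\end{lemma}

\pf Subtract a lattice vector so that $\|y\|\le\varepsilon$. If $\|jy\|\le\varepsilon$ and $j<j_0$, then the lattice point within $\varepsilon$ of $(j+1)y$ has norm at most $3\varepsilon$ and is zero. By induction $\|j_0y\|\le\varepsilon$. \qed

\section{Preparing the states in logarithmic depth}\label{prepare}

We use a list $y_1,\ldots,y_J\in G$ of {\bf steps}, with one control qubit for each. It consists of $2s$ copies of each vector $2^j{\bf u}_i$. Here $0\le j\le N$ for the integer coordinates $i\le k'$, and $-5T\le j\le N$ for the real coordinates. We also take a starting point $y_0\in G$ with $\|y_0\|\le2^{4\kappa}$. For $c\in\{0,1\}^J$ put $x_c=y_0+\sum c_jy_j$.

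For $y_0$ and the steps with $j\geq0$ we compute reduced presentations of their images under $\Phi$. There are $O(srN)=O(\kappa^{14})$ of these. For a step $y$ with $j<0$ we use the presentation $(\exp\hat y,\co)$. Any product of such exponentials has height at most $e^{2sm}$, since $\sum_{j<0}2^j\leq1$. So the number of small steps does not affect any size bound.

We now apply section \ref{products} to these presentations, so that $I_c=\Phi(x_c)$. We get $M,\hgt(v)\le2^{O(\kappa^{15})}$. Regarding the $\theta_i$ of (\ref{shears}) as $m\times m$ matrices, we have for all $c$
\begin{equation}\label{mu}
2+\|\theta_i\|\le\mu,\qquad\mbox{where }\mu=2^{O(\kappa^{15})}.
\end{equation}
Since $T=\kappa^{16}$, any fixed power of $\mu$ is less than $2^{T/2}$.

The output register will hold points $q$ of the grid $\delta^2\ZZ^{2m}$. We identify $\ket q$ with the normalised indicator function of $q+[0,\delta^2)^{2m}$. This embeds the register isometrically in $L^2(\RR^{2m})$.

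\begin{proposition}\label{circuit}
In classical polynomial time we can construct a circuit that maps $\ket c\ket0$ to $\ket c\ket{\phi_c}$, with all work qubits returned to zero, where $\|\phi_c-\psi(x_c)\|_{L^2}\le2^{-T/3}$ for every $c$. It is one layer of Hadamard gates followed by NOT, CNOT and Toffoli gates in depth $O(\log n)$. With one-qubit and unbounded fan-out gates its depth can be made constant.
\end{proposition}

\pf {\em An injective map.} Let $\tilde\theta_i$ be rational matrices within $2^{-10T}$ of the $\theta_i$, computed from $c$ as described at the end of the proof. Let $\tilde B$ be the product (\ref{shears}) formed from them. Then $B$, $\tilde B$ and their inverses have norm at most $\mu^3$, and $\|\tilde B-B\|\le2^{-9T}$.

Write $\lfloor\cdot\rfloor_\delta$ for rounding each coordinate down to a multiple of $\delta$. The rounded shear $(\xi,\xi')\mapsto(\xi,\xi'+\lfloor\tilde\theta\xi\rfloor_\delta)$ permutes $\delta\ZZ^{2m}$, and it is inverted by subtracting the same quantity. Rounding all three shears of $\tilde B$ in this way gives a permutation $\Pi$ of $\delta\ZZ^{2m}$. At every point, $\Pi^{\pm1}$ differs from $\tilde B^{\pm1}$ by at most $3\mu^2\delta\le1$.

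For $w\in\cb\cap\delta\ZZ^{2m}$ write $\Pi^{-1}(w)=z+f$, with $z\in\ZZ^{2m}$ and $f\in[0,1)^{2m}$. Then $\|z\|\le2^{3T}$. Let $\tau(z)$ be $\tilde Bz$ rounded to a nearest point of $\delta^2\ZZ^{2m}$ by a fixed rule, so that $\|\tau(z)-Bz\|\le\delta^2$. Define
\[ F_c(w)=\tau(z)+\delta f\in\delta^2\ZZ^{2m}. \]
We can recover $w$ from $c$ and $q=F_c(w)$. Indeed $\|\tilde B^{-1}q-z\|\le2\delta\mu^3<1/2$, so $z$ is found by rounding. Then $f=(q-\tau(z))/\delta$ and $w=\Pi(z+f)$.

The set $\cb\cap\delta\ZZ^{2m}$ has $(2Q)^{2m}$ points, a power of 2. So Hadamard gates create the uniform superposition of all $w$. We compute $F_c(w)$ into the output register and erase $w$ using the recovery procedure. This leaves the uniform superposition $\phi_c$ over the image of $F_c$.

{\em Accuracy.} The function $\phi_c$ is the normalised indicator of a set of volume $(2W\delta)^{2m}$. Suppose that $\|Bz\|\le W-2^T$. Then $\|z\|\le2^{3T}$, and for every $f\in[0,1)^{2m}\cap\delta\ZZ^{2m}$ we have
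\[ \|\Pi(z+f)-Bz\|\le1+\|\tilde Bf\|+\|(\tilde B-B)z\|<2^T. \]
So $\Pi(z+f)\in\cb$ for all these $f$, and the support of $\phi_c$ contains the whole cube $\tau(z)+[0,\delta)^{2m}$. This cube shares a fraction at least $(1-\delta)^{2m}$ of its volume with $Bz+[0,\delta)^{2m}\subseteq Y(I_c)$. By proposition \ref{basis} and (\ref{count}) there are at least $(1-2^{-T})^{2m+1}(2W)^{2m}$ such $z$. Hence $\langle\phi_c,\psi(x_c)\rangle\ge1-O(m2^{-T})$, which gives the stated bound.

{\em Depth.} In the precomputation we approximate every $v_j$ and $v_j^{-1}$ by an element of $K$, with relative error at most $2^{-12T}/(J+1)$ in each embedding. Products of these give $v^{\pm1}$ with relative error at most $2^{1-12T}$, which is enough for the $\tilde\theta_i$. These elements, and the $\beta_j$, $\gamma_j$ and $M$, are built into the circuit.

The circuit must form four products in $K$, with factors selected by $c$. Write all factors, including 1, as integer polynomials in $\vartheta$ over a common denominator. Substituting a large power of 2 for the variable turns the product of the polynomials into an iterated product of integers, from whose digits the coefficients can be read. A precomputed linear map converts the coefficients to coordinates in the basis $\omega_i$.

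The rest of $F_c$ and of the recovery procedure is a constant number of rounds of integer matrix products, sums and divisions with remainder. All numbers have polynomially many bits. By (F3), both maps have threshold circuits of polynomial size and constant depth. Each layer of such a circuit can be computed reversibly in depth $O(\log n)$, using CNOT trees to copy wires and the usual logarithmic depth circuits for threshold gates. By (F4) it can instead be computed in constant depth with fan-out. Work qubits are cleared by running the layers backwards. \qed

\section{Summary of the construction}

We have a lattice $\Lambda\subset\RR^r$ which encodes the solution, and a family of states $\psi(x)$ that is periodic under $\Lambda$. A shift by much less than $1/Q$ hardly changes the state. A shift that is much further than $1/Q$ from $\Lambda$ changes it substantially. The gap between these two scales is only $2^{13\kappa}$.

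We can prepare $\psi(x_c)$ in logarithmic depth, for steps of length up to $2^N$. Ordinary period finding would need $2^N$ to exceed $Q$. We have instead $\log_2Q=4\kappa^5N$, and it remains to manage with this.

\section{The quantum algorithm for sampling the dual lattice}\label{sample}

Let $\Lambda^*=\{\chi\in\RR^r:\chi\cdot\Lambda\subseteq\ZZ\}$ and $e(a)=e^{2\pi ia}$. For Pell's equation $\Lambda^*=\frac1R\ZZ$. One {\bf run} consists of the following.

\begin{itemize}
\item[1.] Choose $y_0$ uniformly from $G\cap[0,2^{4\kappa})^r$ and construct the circuit of proposition \ref{circuit}.
\item[2.] Apply Hadamard gates to the control qubits, and then apply that circuit.
\item[3.] For each vector $2^j{\bf u}_i$, measure $s$ of its control qubits in the Pauli $X$ basis and the other $s$ in the $Y$ basis.
\end{itemize}

Only polynomially many digits of $y_0$ need be drawn. The remaining digits multiply $v_0$ by a factor closer to 1 than the precision used, and leave $\fb_0$ unchanged. Put
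\[ \rho=2^{8\kappa}/Q,\qquad Q'=2^{7\kappa}Q. \]

\begin{proposition}\label{samples}
From $4\ell$ independent runs we can compute a rational vector $\tilde\chi$. Up to statistical distance $16\ell2^{-2\kappa}$, it is the second member of a random pair $(\chi,\tilde\chi)$ with these properties.\\
(S1) $\chi\in\Lambda^*$, and $|\chi\cdot y|\le Q'\|y\|$ for all $y\in\RR^r$.\\
(S2) $|(\tilde\chi-\chi)\cdot y|\le2^{\kappa-N}\|y\|$ for all $y\in\RR^r$.\\
(S3) $|\EE\,e(\chi\cdot y)|\le2^{-\ell}$ for all $y\in\RR^r$ with $\dist(y,\Lambda)>\rho$.
\end{proposition}

\pf Consider one run. The $r$ vectors of proposition \ref{bounds}(iv) span a parallelepiped of diameter at most $2^\kappa$, whose translates tile $\RR^r$. The part of $G$ in each tile maps uniformly onto $G/\Lambda$. All but a fraction $2r2^{-3\kappa}\le2^{-2\kappa}$ of the range of $y_0$ is covered by complete tiles. At this cost we may take $y_0$ uniform on $G/\Lambda$. At a further cost of $2^{-T/3}$ we may replace every $\phi_c$ by $\psi(x_c)$.

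The characters of the compact group $G/\Lambda$ are $x\mapsto e(\chi\cdot x)$, where $\chi\in\Lambda^*$ has its first $k'$ coordinates in $[0,1)$. Let $p(\chi)$ be the squared norm of the Fourier coefficient of $\psi$ at $\chi$. By Parseval's identity $p$ is a probability distribution, and for $y\in G$
\[ C(y):=\EE_{x\in G/\Lambda}\langle\psi(x),\psi(x+y)\rangle=\sum_\chi p(\chi)e(\chi\cdot y). \]
Averaged over $y_0$, the density matrix of the control qubits has entries $2^{-J}C(x_c-x_{c'})$. It is therefore the mixture, with weights $p(\chi)$, of the product states
\[ \bigotimes_{j=1}^J\frac{\ket0+e(\chi\cdot y_j)\ket1}{\sqrt2}. \]
So we may suppose that $\chi$ is drawn from $p$ and that this product state is measured.

{\em Size of $\chi$.} Let $i>k'$ and $a=2^{-6\kappa}/Q$. Average $1-C(b{\bf u}_i)$ over $b\in[-a,a]$ and use proposition \ref{overlap}(i). This gives
\[ 2^{-3\kappa}\ge\EE\Big[1-\frac{\sin2\pi a\chi_i}{2\pi a\chi_i}\Big]\ge\tfrac12\Pr\big(|\chi_i|>1/a\big). \]
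Thus $\|\chi\|\le2^{6\kappa}Q$ except with probability $2^{-2\kappa}$.

{\em Estimating $\chi$.} By Hoeffding's inequality the measurements give all the cosines and sines of $2\pi2^j\chi_i$ to within $1/10$, except with probability $4Je^{-s/200}\le2^{-2\kappa}$. These determine each $2^j\chi_i$ modulo 1 to within $1/16$. For $i>k'$ we have $|2^{-5T}\chi_i|\le1/4$, so at $j=-5T$ we know the real number itself to within $1/16$. For $i\le k'$ we start at $j=0$. There we may need to change $\chi_i$ by an integer to match the estimate, which keeps $\chi\in\Lambda^*$ and leaves $|\chi_i|\le2$. Now if $2^j\chi_i$ is known to within $1/16$, then $2^{j+1}\chi_i$ is known to within $1/8$, and its estimate modulo 1 improves this to $1/16$. Continuing to $j=N$ gives $\tilde\chi$ with $\|\tilde\chi-\chi\|\le2^{-N}$.

Condition on the two good events. The total statistical cost for the run is now at most $4\cdot2^{-2\kappa}$. For $y\in G$, the value $\EE\,e(\chi\cdot y)$ is within $2^{2-2\kappa}$ of $C(y)$.

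{\em Passing from $G$ to $\RR^r$.} To each of the first $k'$ coordinates of both $\chi$ and $\tilde\chi$, add an independent uniform integer from $[0,Q)$. We claim that then
\begin{equation}\label{fourfifths}
|\EE\,e(\chi\cdot y)|\le4/5\qquad\mbox{whenever }y\in\RR^r\mbox{ and }\dist(y,\Lambda)>\rho.
\end{equation}
The expectation is the old one multiplied by a normalised geometric sum for each $i\le k'$. If one of the first $k'$ coordinates of $y$ is at least $1/Q$ from $\ZZ$, its geometric sum has modulus at most $1/2$. Otherwise round these coordinates to get $y'\in G$ with $\dist(y',\Lambda)>2^{7\kappa}/Q$. By proposition \ref{overlap}(ii), the old expectation at $y$ has modulus at most $3/4+2^{2-2\kappa}+4\pi k'/Q\le4/5$. This proves the claim.

Finally add the pairs from the $4\ell$ runs. Properties (S1) and (S2) follow from $4\ell r\le2^\kappa$. Property (S3) follows from (\ref{fourfifths}) and $(4/5)^4<1/2$. \qed

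\section{Recovering the periods from imprecise samples}\label{recover}

\begin{theorem}\label{post}
Let $(\chi_1,\tilde\chi_1),\ldots,(\chi_t,\tilde\chi_t)$ be independent copies of a pair satisfying (S1)--(S3). From the $\tilde\chi_i$ we can compute, in classical polynomial time, $r$ vectors that with probability at least $1-2^{-2\kappa}$ have norm at most $2^t$ and lie within $\rho$ of the members of a basis of $\Lambda$.
\end{theorem}

\pf Let $X$ and $\tilde X$ be the $t\times r$ matrices with rows $\chi_i$ and $\tilde\chi_i$. Assume the conclusion of lemma \ref{bohr} below. We first show:

\medskip\noindent
$(*)$ {\em If $y\in\RR^r$ and $a\in\ZZ^t$ satisfy $\|Xy-a\|\le2^{-2\ell}$, then $a=X\lambda$ for some $\lambda\in\Lambda$ with $\|y-\lambda\|\le\rho$.}

\medskip\noindent
For $1\le j\le2^{16\kappa}$ the vector $X(jy)$ is within $2^{-\ell-3}$ of $\ZZ^t$, so $jy$ is within $2\rho$ of $\Lambda$. By lemma \ref{multiples} there is $\lambda\in\Lambda$ with $\|y-\lambda\|\le2^{1-16\kappa}\rho$. Since $\rho Q'=2^{15\kappa}$, property (S1) gives $\|Xy-X\lambda\|<1/4$. Both $a$ and $X\lambda$ are integer vectors, so they are equal. This proves $(*)$. It also shows that $X$ is injective, because a whole line cannot stay within $\rho$ of $\Lambda$.

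Using Euclidean norms, define a positive definite rational quadratic form on $\ZZ^t$ by
\[ q(a)=\min_{y\in\RR^r}\big(\|y\|_2^2+2^N\|\tilde Xy-a\|_2^2\big)=a^{\sf T}\big(2^{-N}+\tilde X\tilde X^{\sf T}\big)^{-1}a. \]
The minimum is attained at $y(a)=\tilde X^{\sf T}(2^{-N}+\tilde X\tilde X^{\sf T})^{-1}a$. Apply LLL to $q$, obtaining a basis $a_1,\ldots,a_t$, and output $y(a_1),\ldots,y(a_r)$.

Let $\lambda$ be one of the $r$ independent vectors in proposition \ref{bounds}(iv). Taking $y=\lambda$ and using (S2), we get
\[ q(X\lambda)\le r2^{2\kappa}+2^Nt\,2^{4\kappa-2N}\le2^{3\kappa}. \]
The vectors $X\lambda$ are independent, so (F2) gives $q(a_j)\le2^{2t}$ for $j\le r$. Hence $\|y(a_j)\|\le2^t$ and
\[ \|Xy(a_j)-a_j\|\le2^{t-N/2}+2^{t+\kappa-N}\le2^{-2\ell}. \]
By $(*)$ we have $a_j=X\lambda_j$, with $\lambda_j\in\Lambda$ within $\rho$ of $y(a_j)$.

The group $X\Lambda\subseteq\ZZ^t$ has rank $r$, so it lies in the rational span of $a_1,\ldots,a_r$. These vectors are part of a basis of $\ZZ^t$, so they generate all the integer points of that span. Thus they generate $X\Lambda$, and $\lambda_1,\ldots,\lambda_r$ is a basis of $\Lambda$. \qed

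\begin{lemma}\label{bohr}
Let $H=2^\ell$ and $\eta=1/(8H)$. With probability at least $1-2^{-2\kappa}$, every $y\in\RR^r$ with $\dist(Xy,\ZZ^t)\le\eta$ has $\dist(y,\Lambda)\le2\rho$.
\end{lemma}

\pf For $y$ with $\dist(y,\Lambda)>\rho$, let $P(y)$ be the probability that one sample has $\chi\cdot y$ within $2\eta$ of an integer. On that event $\cos(2\pi\chi\cdot y)\ge1/2$. So (S3) gives $P(y)/2-(1-P(y))\le2^{-\ell}$, and $P(y)\le3/4$.

Call $y$ {\em generic} if $\dist(jy,\Lambda)>\rho$ for all $1\le j<H$. For generic $y$, (S3) gives
\[ \EE\,\Big|\sum_{j=0}^{H-1}e(j\chi\cdot y)\Big|^2\le H+H^22^{-\ell}=2H. \]
If $\chi\cdot y$ is within $2\eta$ of an integer then the terms of the sum lie in a quarter of the circle, and the squared modulus is at least $H^2/2$. Hence $P(y)\le4/H$ for generic $y$.

Multiplication by a nonzero integer preserves volume on the torus $\RR^r/\Lambda$. So the points that are not generic have volume at most $H(2\rho)^r$. Let $\Omega$ be the set of $y\in\RR^r/\Lambda$ with $\dist(y,\Lambda)>\rho$ and $\dist(Xy,\ZZ^t)\le2\eta$. By independence,
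\[ \EE\,{\rm vol}(\Omega)\le H(2\rho)^r(3/4)^t+2^\kappa(4/H)^t. \]
If the conclusion fails at some $y$, then by (S1) the set $\Omega$ contains the cube of radius $\eta/Q'<\rho$ about $y$. This cube has volume $(2\eta/Q')^r$ in the torus. By Markov's inequality the probability of failure is at most
\[ H(\rho Q'/\eta)^r(3/4)^t+2^\kappa(Q'/\eta)^r(4/H)^t. \]
By (\ref{params}) the binary logarithm of the first term is at most $O(r\ell)-0.4t=O(\kappa^9)-0.4\kappa^{10}$. That of the second is at most $O(rT)-t(\ell-2)\le O(\kappa^{17})-\kappa^{18}/2$. So the sum is below $2^{-2\kappa}$. \qed

\medskip We can now assemble the algorithm.

\begin{theorem}\label{main}
Each of the following tasks can be solved in logarithmic quantum depth in the sense of definition \ref{model}, for any $n$ at least the input length.\\
(a) Given a positive non-square $d$, compute $R=\ln(x_1+y_1\sqrt d)$ to within $2^{-n}$, and the least solution of Pell's equation as a power product. For square-free $d$, compute the regulator of $\QQ(\sqrt d)$ to within $2^{-n}$.\\
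(b) Given an order $\co$ in a number field of any degree and invertible ideals $\fa_1,\ldots,\fa_k$, compute generators of $\cu$. In particular, compute generators of the unit group and of $S$-unit groups, and the relations among the classes of the $\fa_i$.\\
(c) Decide whether an invertible ideal of $\co$ is principal, and if so find a generator as a power product.\\
If one-qubit gates and unbounded fan-out gates are allowed, the quantum depth is constant.
\end{theorem}

\pf Place $4\ell t$ independent runs side by side. By proposition \ref{circuit} the resulting circuit has polynomial size and the stated depth. By proposition \ref{samples} and theorem \ref{post}, its output gives a basis of $\Lambda$ to within $\rho$, except with probability $(16\ell t+1)2^{-2\kappa}\le2^{-n}$. Propositions \ref{onto} and \ref{exact} now give (b).

For (c), scale the ideal to be integral and take $k=1$. It is principal exactly when the exponents $z$ of the generators of $\cu$ have greatest common divisor 1. In that case Euclid's algorithm gives a product of these generators with $z=1$.

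For Pell's equation use the example in section \ref{lattices}. The basis is $\pm R$, and proposition \ref{exact} gives the least solution or its inverse according to the sign. For the regulator of the field take the maximal order and keep the two sign lattices. The projection of $\Lambda$ to the real coordinate is generated by the regulator. Its kernel is $\{(z_1,z_2,0):z_1\equiv z_2\bmod2\}$. So the regulator is half the covolume of $\Lambda$, which we know to within $O(2^{2t}\rho)<2^{-n}$. \qed

\section{Further remarks}

Assume the generalised Riemann hypothesis. Then the class group of a number field of discriminant $\Delta$ is generated by the prime ideals of norm at most $12\ln^2|\Delta|$ \cite{bach}. Given the maximal order, theorem \ref{main}(b) therefore computes the class group in logarithmic quantum depth. The hypothesis serves only to supply generators. Orders and discrete logarithms of given ideal classes, including those of imaginary quadratic orders, need no hypothesis.

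Jozsa \cite{joz05} conjectured that every quantum polynomial time computation can be carried out by logarithmic depth quantum circuits interleaved with classical computation. This fails relative to suitable oracles \cite{ccl,cm}. Theorem \ref{main} confirms it for Pell's equation and the other problems listed there, with only one quantum stage.

The improvement is in quantum depth. The number of qubits and gates is a large polynomial, and we made no attempt to optimise the exponents in (\ref{params}). As in \cite{cw}, the classical stages remain sequential. It would be interesting to know whether Pell's equation has logarithmic depth circuits whose size is close to that of Hallgren's.

\end{document}
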